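\documentclass{amsart}
\usepackage{amsmath, amssymb, amsthm}

\title{The covering density of a random lattice}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\rea}{\mathbb{R}}
\newcommand{\fp}{\mathbb{F}_p}
\newcommand{\pr}{\mathbb{P}}
\newcommand{\ex}{\mathbb{E}}
\newcommand{\na}{\mathcal{N}}
\newcommand{\en}{\mathcal{E}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\id}{\mathrm{Id}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\newtheorem{lem}{Lemma}[section]
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{prop}{Proposition}[section]

\begin{document}

\begin{abstract}
The covering density of a unimodular lattice in $\rea^n$ is the least volume of a ball whose translates by the lattice cover space. For a Haar-random lattice it was known to lie between $cn$ and $n^{2+o(1)}$. We show that, in probability, it equals
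\[
\tfrac12 n\log n+n\log\log n+\left(1+\tfrac12\log\tfrac{\pi}{8}\right)n+o(n).
\]
The proof combines R.~Oberlin's $x$-ray recursion for $k$-plane maximal operators with a Gaussian deformation of the lattice.
\end{abstract}

\maketitle

\section{Introduction}

The covering density $\Theta(L)$ of a lattice $L\subset\rea^n$ of covolume one is the least $V$ such that the closed balls of volume $V$ centered at the points of $L$ cover $\rea^n$. One may ask how small $\Theta(L)$ can be, and how large it usually is. For the second question $L$ is drawn from the invariant probability measure on $SL_n(\rea)/SL_n(\mathbb{Z})$, and is called a random lattice.

An answer can be guessed by replacing $L$ with a Poisson process of intensity one. In the work of Janson \cite{ja}, where $n$ is fixed and $V\to\infty$, the number of uncovered regions per unit volume behaves like
\[
\frac{1}{n!}\left(\frac{\sqrt{\pi}\,\Gamma(\frac{n}{2}+1)}{\Gamma(\frac{n+1}{2})}\right)^{n-1}V^{n-1}e^{-V}.
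\]
For $V$ polynomial in $n$, this expression is $e^{\Psi(V)+o(n)}$ with
\[
\Psi(V)=n\log\frac{eV}{n}+\frac n2\log\frac{\pi n}{2}-V.
\]
Setting
\[
V_n=\tfrac12 n\log n+n\log\log n+\left(1+\tfrac12\log\tfrac{\pi}{8}\right)n,
\]
we have, for each fixed real $\gamma$,
\begin{equation}\label{psi}
\Psi(V_n+\gamma n)=-\gamma n+o(n).
\end{equation}
Since $\rea^n/L$ has volume one, this suggests that the last uncovered region disappears near $V_n$. The known Poisson approximations for random lattices, from that of Rogers \cite{ro2} to that of Klartag \cite{kl2}, concern sets of volume at most $cn$. They do not reach $V_n$, where the points of a ball are far from linearly independent.

In \cite{cfr} Coxeter, Few and Rogers showed that every covering by equal balls has density at least $(e^{-3/2}+o(1))n$. Rogers \cite{ro3} found lattices with $\Theta(L)\leq n(\log n)^{C}$. This was improved by Gao, Liu, Pikhurko and Sun \cite{glps} and by Li and Liu \cite{ll}, and the recent preprint \cite{oa} gives lattice coverings of density $Cn\log n$ for every convex body. For a random lattice, Str\"ombergsson \cite{st} proved an exponential upper bound. Ordentlich, Regev and Weiss \cite{orw1} lowered it to $n^{2+o(1)}$ by means of Kakeya sets in finite fields, and asked whether the exponent could be improved. To our knowledge no lower bound of order larger than $n$ has appeared. Without the lattice condition, Dumer \cite{du} obtained density $(\frac12+o(1))n\log n$, and Bukh, Gao, Liu, Pikhurko and Sun \cite{bglps} showed that independent random centers do no better.

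We prove that the Poisson guess is correct, from above and from below.

\begin{thm}\label{main}
Let $L$ be a random lattice in $\rea^n$. For every $\gamma>0$,
\[
\pr\left(|\Theta(L)-V_n|>\gamma n\right)\to0\quad\text{as } n\to\infty.
\]
\end{thm}

In particular, lattices attain Dumer's constant.

\begin{cor}
For all large $n$ there is a lattice covering of $\rea^n$ by equal balls with density at most $\frac12n\log n+n\log\log n+0.54\,n$.
\end{cor}

In Section \ref{recursive} we show that all balls of volume $e^{C\log^2 n}$ contain nearly the same number of lattice points. We use the idea of Oberlin \cite{ob}, who built on Bourgain \cite{bg}: an average over a $k$-plane is an iterated $x$-ray transform, and each iteration improves an exponent by a factor of two, so that about $\log_2 n$ iterations suffice.

The passage from this volume to $V_n$ is prepared in Sections \ref{directions} and \ref{gaussian}. We deform the Euclidean norm by a small Gaussian quadratic form, as Klartag did for packings in \cite{kl1}. This leaves the law of $\Theta(L)$ unchanged. The form has about $n^2/2$ coefficients, and we show that it moves the lattice points near a given center as if they were independent, even for events of probability $n^{-n}$. The upper bound in Theorem \ref{main} is then proven in Section \ref{upper}, and the lower bound in Section \ref{lower}.

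Throughout, $n$ is large, $\lambda=\log n$, and ``with high probability'' means with probability $1-o(1)$. The unit ball of $\rea^j$ has volume $\kappa_j$, and $R=\kappa_n^{-1/n}\sim\sqrt{n/(2\pi e)}$. No attempt is made to optimize the auxiliary exponents.

\section{A recursive bound for lattice point counts}\label{recursive}

We first record the mean value formula of Siegel and Rogers \cite{ro1}. For $j\leq n-1$ and Borel $F\geq0$, the expected sum of $F$ over linearly independent $j$-tuples from $L$ is $\int F$. Let $x$ be uniform in $\rea^n/L$ and $\Lambda=L+x$. Applying the formula to the differences $y_i-y_1$ gives
\begin{equation}\label{mean}
\ex\sum_{\substack{y_1,\dots,y_j\in\Lambda\\ \text{linearly independent}}}F(y_1,\dots,y_j)=\int_{(\rea^n)^j}F,\qquad 1\leq j\leq n.
\end{equation}
If $\Lambda$ is instead the union of two independent uniform cosets of $L$, the same argument bounds the left side by $2^j\int F$. For one coset, the cases $j=1,2$ show that $\sum_{y\in\Lambda}\phi(y)$ has mean $\int\phi$ and variance $\int\phi^2$.

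For $f$ on $\fp^n$, a vector $\xi$, and a $k$-dimensional subspace $M$, define the $x$-ray transform and the $k$-plane maximal operator by
\[
f_\xi(x)=\frac1p\sum_{u\in\fp}f(x+u\xi),\qquad \na^k[f](M)=\max_x\ p^{-k}\sum_{y\in x+M}f(y).
\]
In this section $|E|$ denotes normalized measure.

\begin{prop}\label{kplane}
Let $k=\lceil\log_2n\rceil$ and let $E\subset\fp^n$ satisfy $|E|\leq p^{-4}$. Then $\na^k[\chi_E](M)\leq k/p$ for all but a proportion $2k/p$ of the subspaces $M$.
\end{prop}

\begin{proof}
Let $\xi_1,\dots,\xi_k$ be independent and uniform. Put $f_0=\chi_E$ and $f_j=(f_{j-1})_{\xi_j}$. Put $E_0=E$, and let $E_j$ be the set of $x$ such that $x+u\xi_j\in E_{j-1}$ for at least two values of $u$. By induction, $f_j\leq j/p$ off $E_j$.

For uniform $x$, the points $x+u\xi_j$ are pairwise independent. Hence $|E_j|$ has conditional expectation at most $p^2|E_{j-1}|^2$. With probability at least $1-k/p$ we therefore have
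\[
p^3|E_j|\leq(p^3|E_{j-1}|)^2\quad\text{for all } j\leq k.
\]
Then $|E_k|\leq p^{-3-2^k}<p^{-n}$, so $E_k$ is empty. The $\xi_j$ are linearly independent with probability at least $\frac12$. Given this, their span $M$ is uniform and $\na^k[\chi_E](M)=\max f_k$.
\end{proof}

Call $L$ \emph{equidistributed} if its nonzero vectors have length at least $R/2$, and every ball $B$ of volume $v\leq2^n$ satisfies
\begin{equation}\label{count}
|\#(L\cap B)-v|\leq 4v/n+e^{C\lambda^2}.
\end{equation}

\begin{prop}\label{equi}
For a suitable absolute constant $C$, a random lattice is equidistributed with high probability.
\end{prop}

\begin{proof}
A nonzero vector shorter than $R/2$ exists with probability at most $2^{-n}$. Take a prime $p\in[n^4,2n^4]$ and $k$ as above. Fix $v\in[p^{k+6},3^n]$, let $\varrho$ be the corresponding radius, and put $v'=v/p^k$. Let $\mathcal F$ be the event that $L$ has no such short vector, but some ball $B(x,\varrho)$ contains $N$ points of $L$ with $|N-v|>v/n$.

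Let $L'$ be the kernel of a uniformly random surjection $L\to\fp^k$. Then $p^{-k/n}L'$ is a random lattice, and, given $L'$, the group $L/L'$ is a uniform $k$-dimensional subspace of $p^{-1}L'/L'\cong\fp^n$. Indeed, both descriptions give the invariant probability measure on the homogeneous space of pairs $(L',L)$.

On $\mathcal F$ the $N$ points are distinct modulo $pL$. So the number of them in a uniform coset of $L'$ has mean $N/p^k$, and variance at most its mean. By Chebyshev's inequality, with conditional probability at least $\frac12$, this number differs from $v'$ by more than $v'/(2n)$ for at least half of the cosets. Assume that this happens.

Let $E\subset\rea^n/L'$ be the set of $z$ for which one of the numbers $\#(L'\cap B(z,\varrho\pm\varrho n^{-3}))$ differs from $v'$ by more than $v'/(2n)$. Then $E$ contains at least half of $z+L/L'$ whenever $|z-x|\leq\varrho n^{-3}$. The variance formula gives $\ex|E|\lesssim n^2/v'$, so $|E|\leq p^{-4}$ outside an event of probability $O(1/p)$. In that case the $\varrho$-balls about $L'$ cover more than half of the torus, and so the $2\varrho$-balls cover all of it.

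Choose, depending only on $L'$, a translate of $p^{-1}L'/L'$ on which $E$ has density at most $p^{-4}$. It has a point within $2\varrho/p\leq\varrho n^{-3}$ of $x$. On this translate $\na^k[\chi_E](L/L')\geq\frac12$, and Proposition \ref{kplane} gives $\pr(\mathcal F)\lesssim k/p$.

Apply this to the $O(n^2)$ volumes $p^{k+6}(1+1/n)^i\leq 3^n$. Since $p^{k+6}=e^{O(\lambda^2)}$, monotonicity gives (\ref{count}).
\end{proof}

Proposition \ref{equi} is not itself new. Stronger estimates of this kind are due to Ordentlich, Regev and Weiss \cite{orw2} and to Lund \cite{lu}. The passage from lattices to finite fields comes from \cite{orw1}, and the use of Chebyshev's inequality from Dhar and Dvir \cite{dd}. Repeated squaring of an exceptional density also appears in \cite{ro3}.

\section{Nearly independent directions}\label{directions}

From now on $V=V_n\pm\gamma n$ with $\gamma>0$ fixed, and
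\[
\tau=\lambda^{1.1},\qquad S=\lambda^{2.4},\qquad \epsilon_n=\exp(-n^{1.005}).
\]
Define $r\sim R$ by $\kappa_nr^n=Ve^{-\tau^2/2}$, and write $s(y)=n\log(|y|/r)$ and $\theta_y=y/|y|$. Thus
\begin{equation}\label{volume}
\vol\{s\leq u\}=Ve^{u-\tau^2/2}\leq e^u.
\end{equation}
The points that matter for a center $x$ will be those of
\[
T_x=\{y\in L+x:\tau^2/4\leq s(y)\leq S\}.
\]
By \emph{few} we mean $e^{O(\lambda^2)}$. If $L$ is equidistributed, a ball of volume at most one contains few points of any coset. We often use the cap bound $\pr(\ip{\theta}{v}\geq a)\leq e^{-na^2/2}$, for $|v|=1$, $a\geq0$, and $\theta$ uniform in the unit sphere or ball.

Give the traceless symmetric matrices the Hilbert--Schmidt inner product, and consider the unit vectors and the quadratic form
\[
w_y=\frac{\theta_y\theta_y^{\mathsf T}-\id/n}{\sqrt{1-1/n}},\qquad
\en(a)=\sum_{y\neq y'}a_ya_{y'}\ip{w_y}{w_{y'}}.
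\]
Note that $\ip{w_y}{w_{y'}}=(n\ip{\theta_y}{\theta_{y'}}^2-1)/(n-1)$. Call a set $T$ \emph{regular} if $\#T\leq e^{\lambda^6}$ and
\begin{equation}\label{regular}
|\en(a)|\leq n^{-1.15}(\|a\|_1+n)^2\quad\text{for all } a\in[-1,1]^T.
\end{equation}
Individual correlations are typically of size $1/n$, so (\ref{regular}) expresses cancellation. Subsets of regular sets are regular. If $T$ is regular and $j\in[n^{0.9},n^{1.1}]$ is an integer, any sum of $j$ of the $w_y$ has squared norm at most $2j$. Consequently, for a matrix $B$ and $u>0$,
\begin{equation}\label{moved}
2|B|^2<ju^2\quad\text{implies}\quad\#\{y\in T:\ip{B}{w_y}\geq u\}<j.
\end{equation}

\begin{prop}\label{structure}
With high probability $L$ is equidistributed, and the following hold outside sets of $x$ and of $(x,x')$ of measure at most $\epsilon_n$.
\begin{enumerate}
\item[(i)] After deleting few points, $T_x$ is a union of two regular sets, and is regular if $\dist(2x,L)>2\lambda^2$.
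\item[(ii)] If $2x$, $2x'$, $x+x'$ and $x-x'$ all have distance more than $2\lambda^2$ from $L$, then $T_x\cup T_{x'}$ is regular after deleting few points.
\end{enumerate}
\end{prop}

Say that $y\neq y'$ are \emph{correlated} if $|\ip{\theta_y}{\theta_{y'}}|>n^{-0.49}$. Below, $\Lambda$ is a union of one or two independent uniform cosets $L+x_i$. The source of the cancellation is the next lemma.

\begin{lem}\label{cancel}
With probability at least $1-\exp(-n^{1.03})$, every $T\subset\Lambda\cap\{s\leq\lambda^5\}$ with $\#T\leq e^{\lambda^6}$ and no correlated pair is regular.
\end{lem}

\begin{proof}
Let $m=\lfloor n^{0.8}\rfloor$. For independent uniform unit vectors $\theta_1,\dots,\theta_m$ put
\[
M_j=\sum_{i\leq j}(\theta_i\theta_i^{\mathsf T}-\id/n),\qquad Z_j=\sum_{i<i'\leq j}(n\ip{\theta_i}{\theta_{i'}}^2-1).
\]
Then $Z_{j+1}-Z_j=n\ip{M_j\theta_{j+1}}{\theta_{j+1}}$. Until $|Z_j|$ first exceeds $n^{1.44}/3$, we have $|M_j|^2\leq j+2Z_j/n\leq2m$. Let $u=\pm1/(6\sqrt m)$, and let $G$ be a standard Gaussian vector. Jensen's inequality in the radial variable gives, conditionally on $M_j$,
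\[
\ex e^{u(Z_{j+1}-Z_j)}\leq\ex e^{u\ip{M_jG}{G}}\leq e^{2u^2|M_j|^2}\leq e.
\]
By optional stopping, $\max_j|Z_j|>n^{1.44}/3$ has probability at most $2\exp(m-n^{1.04}/18)$. By (\ref{mean}) and (\ref{volume}), with the stated probability $|\en(\chi_I)|\leq n^{0.44}$ for every linearly independent $I\subset\Lambda\cap\{s\leq\lambda^5\}$ with $\#I\leq m$.

Now let $I\subset T$ be any set with $\#I\leq m$. The Gram matrix of its directions has squared Hilbert--Schmidt distance at most $m^2n^{-0.98}$ from the identity, and so has corank at most $n^{0.62}$. Deleting that many points leaves an independent set, and changes $\en(\chi_I)$ by at most $4n^{0.62}mn^{-0.98}$. Hence $|\en(\chi_I)|\leq5n^{0.44}$.

Given $a\in[0,1]^T$, put each $y$ in $I$ independently with probability $\delta a_y$, where $\delta=m/(8\|a\|_1+8n)$. Then $\ex\,\en(\chi_I)=\delta^2\en(a)$, and the event $\#I>m$ contributes $o(1)$ by Chernoff's bound. Thus $|\en(a)|\lesssim n^{-1.16}(\|a\|_1+n)^2$. For signed $a$, use $\en(a)=2\en(a^+)+2\en(a^-)-\en(|a|)$.
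\end{proof}

\begin{proof}[Proof of Proposition \ref{structure}]
In $\bigcup_iT_{x_i}$ choose a maximal family of disjoint correlated pairs whose members are all linearly independent. Let $F$ be their span. By (\ref{mean}), the probability that such a family can have $j=\lceil n^{0.99}\rceil$ pairs is at most
\[
(2e^S)^{2j}\left(2e^{-n^{0.02}/2}\right)^j\leq\exp(-n^{1.01}/3).
\]
By Markov's inequality and Proposition \ref{equi}, we may assume that $\dim F\leq2n^{0.99}$, that the conclusion of Lemma \ref{cancel} holds, and that $L$ is equidistributed.

For a unit vector $v$, the cap $\{s\leq S,\ \ip{y}{v}\geq\lambda^2\}$ lies in a ball of squared radius $r^2e^{2S/n}-\lambda^4$, whose volume is less than one. So few points have $|\ip{y}{v}|\geq\lambda^2$. Delete these points for each $v$ in an orthonormal basis of $F$. Do the same for the direction of each nonzero vector shorter than $R/4$ in the cosets $L+x_i\pm x_{i'}$. Each coset has at most one vector this short.

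The remaining points have length $(1+o(1))R$, and their projections to $F$ have length $o(R)$. If two of them, $y$ and $y'$, are correlated, maximality forces their projections to $F^\perp$ to be parallel. Hence $z=y\pm y'$ has length $o(R)$ for one choice of sign. By the second deletion,
\[
|z|^2=\ip{y}{z}\pm\ip{y'}{z}\leq2\lambda^2|z|.
\]
As $z$ cannot be a nonzero vector of $L$, the distance hypotheses exclude such a pair. For a single coset and no distance hypothesis, $z=y+y'$ is the unique short vector of $L+2x$. The correlated pairs then form a matching, and we split the points into two sets containing no such pair. Lemma \ref{cancel} finishes the proof.
\end{proof}

\section{The Gaussian method}\label{gaussian}

Let $A$ be a standard Gaussian traceless symmetric matrix, independent of $L$. Put
\[
X_y=\ip{A}{w_y},\qquad Q=\id-\frac{2\tau A}{\sqrt{n(n-1)}},\qquad Q(y)=\ip{Qy}{y}=|y|^2\left(1-\frac{2\tau X_y}{n}\right).
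\]
We have $\|A\|_{op}\leq\lambda\sqrt n$ except with probability $e^{-cn\lambda^2}$. Call $x$ a \emph{$u$-hole} if $Q(y)\geq r^2(1+2u/n)$ for all $y\in L+x$. Let $t=\lambda^{-2}$.

\begin{prop}\label{holes}
The following hold with high probability.
\begin{enumerate}
\item[(a)] If $V=V_n+\gamma n$, there is no $3t$-hole.
\item[(b)] If $V=V_n-\gamma n$, there is a $(-6t)$-hole.
\end{enumerate}
\end{prop}

\begin{proof}[Proof of Theorem \ref{main}]
Let $g=(\det Q)^{-1/(2n)}Q^{1/2}$ when $Q$ is positive definite, and $g=\id$ otherwise. Then $gL$ is a random lattice. With high probability $|A|^2=n^2/2+O(n\lambda)$, and expanding the logarithm gives $\log\det Q=-\tau^2+O(n^{-0.4})$. So $\{Q<r^2\}$ has volume $V(1+O(n^{-0.4}))$. If $u$ is the largest number for which a $u$-hole exists, then
\[
\Theta(gL)=V(1+O(n^{-0.4}))(1+2u/n)^{n/2}.
\]
Since $Vt=o(n)$ and $\gamma$ is arbitrary, Proposition \ref{holes} gives the theorem.
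\end{proof}

Proposition \ref{holes} rests on three lemmas. The first describes a change of center. Put
\[
\sigma_\zeta(y)=s(y)+\ip{\theta_y}{\zeta}+\frac{|\zeta|^2}{2n},\qquad z(\zeta)=\frac rnQ^{-1}\zeta.
\]

\begin{lem}\label{linear}
Suppose $\|A\|_{op}\leq2\lambda\sqrt n$ and $|\zeta|\leq\lambda^3\sqrt n$. If $|s(y)|\leq n^{0.6}$, then
\[
\frac{n\,(Q(y+z(\zeta))-r^2)}{2r|y|}=\sigma_\zeta(y)-\tau X_y+O\left(n^{-0.4}(1+|s(y)|)\right).
\]
If $s(y)>n^{0.6}$, the left side is positive.
\end{lem}

\begin{proof}
With $s=s(y)$, the left side equals
\[
n\sinh(s/n)-\tau e^{s/n}X_y+\ip{\theta_y}{\zeta}+e^{-s/n}\frac{\ip{Q^{-1}\zeta}{\zeta}}{2n}.
\]
Now use $|X_y|\lesssim\lambda\sqrt n$ and $\|Q^{-1}-\id\|_{op}\lesssim\tau\lambda/\sqrt n$.
\end{proof}

For such $A$ we have $e^{-o(n)}\leq\det Q\leq1$. So $\{z(\zeta):|\zeta|\leq\rho\}$ has volume between $b(\rho)$ and $b(\rho)e^{o(n)}$, where $b(\rho)=\kappa_n(r\rho/n)^n$. Stirling's formula gives
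\begin{equation}\label{stirling}
\frac{\kappa_n\rho^n}{n!}\left(\frac{V}{2\sqrt e}\right)^ne^{-V}=b(\rho)\,e^{\Psi(V)+o(n)}.
\end{equation}

We will observe the $X_y$ through a little noise. Let $K=n^{0.01}$, and let the $Y_y$ be independent with density $\frac K2e^{-K|u|}$. On any set of at most $e^{\lambda^6}$ points, all $|Y_y|\leq t$ with probability at least $\frac12$. Let $f$ be the density of $\tau X_y+Y_y$, and $q(u)=\int_u^\infty f$. Then $f$ is even and decreases on $[0,\infty)$, both $\log f$ and $\log q$ are $K$-Lipschitz, and $(\log f)''\geq-\tau^{-2}$ since $f$ is a Gaussian convolution. Exponential moments give
\begin{equation}\label{tails}
q(\tau^2/8)\leq2e^{-\tau^2/128},\qquad q(u)\leq2e^{2\tau^2-2u},
\end{equation}
and, with (\ref{volume}),
\begin{equation}\label{intensity}
\int q(s(y)-u)\,dy=\int f(s(y)-u)\,dy=\frac{Ve^u}{1-K^{-2}}.
\end{equation}

\begin{lem}\label{mass}
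Let $L$ be equidistributed, $|u|\leq\lambda$, and $S/2+1+|\zeta|^2/n\leq S'\leq\lambda^5$. For any $x$, few points of $(L+x)\cap\{\tau^2/4\leq s\leq S'\}$ have $\sigma_\zeta<\tau^2/4$. If $T$ results from deleting these and few others, then
\[
\sum_{y\in T}q(\sigma_\zeta(y)-u)=(1+O(n^{-0.01}))Ve^u.
\]
\end{lem}

\begin{proof}
Let $z=r\zeta/n$. By Lemma \ref{linear} with $A=0$, the numbers $\sigma_\zeta(y)$ and $s(y+z)$ differ by $O(n^{-1/3})$ if either has absolute value at most $\lambda^6$. Otherwise they have the same sign. Since $\vol\{s\leq\tau^2/3\}<1$, the first claim follows.

Let $\bar q(v)=q(\max(v,\tau^2/8))$ and $u'=u+O(n^{-1/3})$. Restrict $\bar q(s(\cdot)-u')$ to either $\{s\leq\lambda^6\}$ or $\{s\leq S/4\}$. Each restriction is a superposition of indicators of balls. By (\ref{count}), (\ref{tails}) and (\ref{intensity}), its sum over $L+x+z$ is $(1+O(n^{-0.01}))Ve^u$. Here we use that few terms of size $\max\bar q$ sum to at most $e^{-c\tau^2}$.

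The first restriction gives the upper bound, since the terms with $s(y+z)>\lambda^6$ are negligible by (\ref{tails}). The second gives the lower bound, provided few points with $s(y+z)\leq S/4$ are missing from $T$. Few have $s(y)<\tau^2/4$. Those with $s(y)>S'$ satisfy
\[
|y+2z|^2=2|y+z|^2-|y|^2+2|z|^2\leq r^2,
\]
so there are few of these as well.
\end{proof}

Let $W=\lambda^{0.9}$. Given numbers $m_y$, define the \emph{readings}
\[
\xi_y=\min(m_y-\tau X_y+Y_y,\,W).
\]
Write $\pr_1$ for the law of $(X,Y)$ described above, and $\pr_0$ for the law in which the $X_y$ are replaced by independent standard Gaussians. We compare them by the interpolation of Slepian \cite{sl}.

\begin{lem}\label{compare}
Let $T$ be regular and $\sum_{y\in T}q(m_y-W-2)\leq n^{1.005}$. If the event $E$ depends only on $(\xi_y)_{y\in T}$, then
\[
e^{-n^{0.9}}\leq\frac{\pr_1(E)+\epsilon_n}{\pr_0(E)+\epsilon_n}\leq e^{n^{0.9}}.
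\]
\end{lem}

\begin{proof}
For $0\leq u\leq1$, let $\pr_u$ give the $X_y$ unit variances and correlations $u\ip{w_y}{w_{y'}}$. They are then inner products of a standard Gaussian vector with unit vectors that still satisfy (\ref{moved}). Write $h_y=m_y-\tau X_y$.

Given $X$, the readings have a product density with respect to Lebesgue measure on $(-\infty,W)$ plus an atom at $W$. Let $a_y$ be the logarithmic derivative in $X_y$ of the factor belonging to $y$. Then $|a_y|\leq\tau K$ always, and $|a_y|\leq\tau Ke^{-K}$ if $\xi_y=W$ and $h_y>W+1$. Differentiating the Gaussian density in $u$ and integrating by parts gives, for $0<u<1$,
\begin{equation}\label{slepian}
\frac{d}{du}\pr_u(E)=\frac12\ex_u[\chi_E\,\en(a)].
\end{equation}

Let $N=\lceil n^{1.01}\rceil$. The expected number of $h_y\leq W+2$ is at most $2n^{1.005}$, so with probability at least $\frac12$ there are at most $N$. By (\ref{moved}), a Gaussian sample with $2N$ values $h_y\leq W+1$ is at distance at least $\sqrt{N/2}/\tau$ from this event. By Gaussian isoperimetry, such samples have probability at most $e^{-N/(4\tau^2)}$. Also, the probability that $n$ of the $|Y_y|$ exceed $1$ is at most $(\#T\,e^{-K})^n$.

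Outside these two events $\|a\|_1\leq3\tau KN$, and (\ref{regular}) gives $|\en(a)|\leq n^{0.9}$. On them we use $|\en(a)|\leq(\tau K\#T)^2$. So (\ref{slepian}) is at most $n^{0.9}(\pr_u(E)+\epsilon_n)$ in absolute value, and we integrate in $u$.
\end{proof}

Unless stated otherwise we take $m_y=s(y)$. By Lemma \ref{mass}, the summability hypothesis of Lemma \ref{compare} then holds on subsets of $T_x\cup T_{x'}$. For compact $G\subset\rea^n$, let $H(T,G)$ be the event that some $\zeta\in G$ satisfies
\[
\xi_y+\ip{\theta_y}{\zeta}+\frac{|\zeta|^2}{2n}\geq0\quad\text{for all } y\in T\text{ with }\xi_y<W.
\]
Deleting points from $T$ enlarges this event. For a linearly independent set $I$, let $\Delta(I)$ be the $\#I$-dimensional volume of the parallelepiped spanned by its directions $\theta_y$.

\section{Excluding deep holes}\label{upper}

In this section $V=V_n+\gamma n$, $\rho=\sqrt n\,\lambda^{-3/4}$ and $\beta=\rho^2/(2n)$. Let $B_\rho$ be the closed ball of radius $\rho$ about $0$. Define
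\[
\Xi_x=\sum_I\Delta(I)\int_{C(I)\cap B_\rho}\ \prod_{y\in I}f(s(y)+\beta+\ip{\theta_y}{\zeta})\,d\zeta.
\]
Here $I$ runs over linearly independent subsets of $T_x$, $C(I)$ is the cone they generate, and $d\zeta$ is Lebesgue measure on their span. The empty set contributes $1$.

\begin{prop}\label{first}
We have $e^{-V}\ex\,\Xi_x\leq b(\rho)e^{\Psi(V)+o(n)}$, the expectation being over $L$ and $x$. If $L$ is equidistributed and $T$ is $T_x$ with few points deleted, then $\pr_0(H(T,B_\rho))\leq e^{-V+o(n)}\,\Xi_x$.
\end{prop}

\begin{proof}[Proof of Proposition \ref{holes}(a)]
We may assume that $L$ satisfies Proposition \ref{structure}, that $gL$ is equidistributed, and that $A$ obeys the bounds used in the proof of Theorem \ref{main}. Suppose $x_0$ is a $3t$-hole.

First let $\dist(2x_0,L)>3\lambda^2$. Let $\Phi_x(A)$ be the probability of $H(T_x,B_\rho)$ given $A$. If $x=x_0-z(\zeta)$ with $|\zeta|\leq\rho$, then Lemma \ref{linear} gives $\sigma_\zeta(y)-\tau X_y\geq2t$ on $T_x$, and so $\Phi_x(A)\geq\frac12$. Hence $\int\Phi_x(A)\,dx\geq b(\rho)/4$, where we integrate over those $x$ for which $T_x$ is regular after few deletions. By Lemma \ref{compare}, Proposition \ref{first} and (\ref{psi}), the expectation of this integral, restricted to equidistributed $L$, is at most $b(\rho)e^{-\gamma n+o(n)}$. So this case has probability $o(1)$.

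Now let $\dist(2x_0,L)\leq3\lambda^2$. Sort the points of $L+x_0$ by the integer part $j\geq0$ of $\frac n2\log(Q(y)/r^2)$. For $j\leq n/2$ there are at most $e^{O(\lambda^2)+j}$ of them. Let $z$ be uniform in $\{Q\leq\lambda^{-8}\}$. By the cap bound, a given point has $Q(y+z)<r^2(1+4t/n)$ with probability at most $\exp(-c(t+j)^2\lambda^8)$, and for $j>n/2$ this is impossible. So the $2t$-holes $x$ with $\dist(2x,L)\leq4\lambda^2$ have measure at least $\frac12\kappa_n\lambda^{-4n}$.

On the other hand, fix a nonexceptional $x$. By Lemma \ref{mass}, one of the two regular sets in Proposition \ref{structure}(i) has $\sum q(s(y))\geq0.49V$. If $x$ is a $2t$-hole, all readings on this set are nonnegative with conditional probability at least $\frac12$. By Lemma \ref{compare}, $x$ is a $2t$-hole with probability at most $e^{-V/3}$. Doubling preserves measure on $\rea^n/L$, so the set of holes just found has expected measure at most
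\[
\kappa_n(4\lambda^2)^ne^{-V/3}+\epsilon_n=o(\kappa_n\lambda^{-4n}).
\]
This case too has probability $o(1)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{first}]
On $H(T,B_\rho)$, the polyhedron
\[
\{\zeta:\xi_y+\beta+\ip{\theta_y}{\zeta}\geq0\text{ whenever }\xi_y<W\}
\]
meets $B_\rho$. Its point $\zeta$ nearest to the origin lies in $C(I)$ for a linearly independent set $I$ of active constraints. The readings on $I$ determine $\zeta$, and $\zeta\mapsto(\ip{\theta_y}{\zeta})_{y\in I}$ has Jacobian $\Delta(I)$ on the span of $I$. Given these readings, each other $y\in T$ independently excludes $\zeta$ with probability
\[
q\big(s(y)+\max(-W,\beta+\ip{\theta_y}{\zeta})\big)\geq q(\sigma_\zeta(y)+\beta)-q(\sigma_{2\zeta}(y)+W-1).
\]
Discard the few points with $\sigma_\zeta$ or $\sigma_{2\zeta}$ below $\tau^2/4$. By Lemma \ref{mass} and $V\beta=o(n)$, the remaining probabilities sum to at least $V-o(n)$. Summing over $I$ proves the second claim.

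For the first, apply (\ref{mean}) and integrate out the radii with (\ref{intensity}). With $I=\{\theta_1,\dots,\theta_j\}$ a set of independent uniform directions and $U=\sum\theta_i$, we get
\[
\ex\,\Xi_x\leq e^{o(n)}\sum_{j=0}^n\frac{V^j}{j!}\,\ex\left[\Delta(I)\vol_j(C(I)\cap B_\rho)\,e^{\rho|U|}\right].
\]
Splitting at $|U|=\sqrt n\,\lambda^{1/4}$ gives $e^{\rho|U|}\leq e^{n/\sqrt\lambda}+e^{|U|^2/4-n\sqrt\lambda/8}$. Since $\ex e^{\ip{U}{v}}\leq e^{|v|^2/2}$, we have $\ex e^{|U|^2/4}\leq2^{n/2}$. Also $\sum_j(V\rho)^j\kappa_j/j!=e^{O(n\log\lambda)}$. So the second term contributes at most $1$ to the sum.

For the first term, changing the signs of the $\theta_i$ preserves $\Delta(I)$, and the resulting $2^j$ cones tile the span. As $\ex\Delta(I)^2=\prod_{i<j}(1-i/n)$, we obtain $\ex\,\Xi_x\leq e^{o(n)}\sum_jv_j$, where
\[
v_j=\left(\frac{V\rho}{2}\right)^j\frac{\kappa_j}{j!}\left(\frac{n!}{(n-j)!\,n^j}\right)^{1/2}.
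\]
From $\kappa_{j-1}\leq\sqrt j\,\kappa_j$ and $V\geq n\lambda/3$ we get $v_{j-1}/v_j\leq6\lambda^{-1/4}\sqrt{n/(n-j+1)}$. Hence, by Cauchy--Schwarz,
\[
\sum_jv_j\leq v_n\sum_{i\geq0}\frac{(6\lambda^{-1/4}\sqrt n)^i}{\sqrt{i!}}\leq\sqrt2\,e^{36n/\sqrt\lambda}\,v_n.
\]
Now (\ref{stirling}) gives the claim.
\end{proof}

\section{Finding a deep hole}\label{lower}

In this section $V=V_n-\gamma n$ and
\[
\rho=\sqrt n\,\lambda^{-1/3},\quad\beta=\frac{(1-1/n)^2\rho^2}{2n},\quad D=\frac{\sqrt n}{\lambda^{10}},\quad\ell_0=\frac{D^2}{\lambda^{2.5}},\quad\ell_1=\frac{n}{\lambda^3}.
\]
A second moment argument will produce an approximate hole with probability $e^{-O(n^{0.9})}$. Concentration of measure then makes this probability high, as in Frieze \cite{fr}. A small move of the center turns the approximate hole into a true one.

Give each point the weight $\omega(y)=\max(1,s(y)/S)$, and put $\omega(I)=\sum_{y\in I}\omega(y)$. Let $\nu_y=f(s(y)+\beta)$. Let $\mathcal I$ be the family of linearly independent $n$-subsets of $T_x$ whose open cone contains $e_1$ or $-e_1$. Call $x$ \emph{typical} if $\Lambda=L+x$ has the following properties.
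\begin{enumerate}
\item[(T1)] $s\geq\tau^2/3$ on $\Lambda$, $\ \sum_{y\in\Lambda}e^{-2S\omega(y)}\leq1$, and $\dist(2x,L)>2\lambda^2$.
\item[(T2)] $T_x^+=\Lambda\cap\{s\leq\lambda^5\}$ is regular.
\item[(T3)] If $I\subset\Lambda$ and $\omega(I)\leq\ell_1$, the Gram matrix of $(\theta_y)_{y\in I}$ has spectrum in $[0.9,1.1]$.
\item[(T4)] $\sum_{I\in\mathcal I}\Delta(I)\prod_{y\in I}\nu_y\geq e^{-\gamma n/3}\,(V/(2\sqrt e))^n/n!$.
\end{enumerate}
For typical $x$ define
\begin{gather*}
G_x=\{\zeta:(1-1/n)\rho\leq|\zeta|\leq\rho,\ |\ip{\theta_y}{\zeta}|\leq W\omega(y)\text{ for all }y\in\Lambda\},\\
\|A\|_x=\max_{I\subset\Lambda,\ \omega(I)\leq\ell_0}\Big(\sum_{y\in I}X_y^2\Big)^{1/2}.
\end{gather*}
Since $\omega=1$ on $T_x$, the event $H(T_x,G_x)$ says exactly that some $\zeta\in G_x$ has
\begin{equation}\label{event}
\sigma_\zeta(y)-\tau X_y+Y_y\geq0\quad\text{for all } y\in T_x.
\end{equation}
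Let $\pi_x$ be its $\pr_0$-probability, and $\Phi_x(A)$ its probability given $A$. Put $F_x(A)=\Phi_x(A)$ if
\[
\|A\|_{op}\leq\lambda\sqrt n,\qquad\|A\|_x\leq3D,\qquad\Phi_x(A)\geq e^{-n\lambda^2},
\]
and $F_x(A)=0$ otherwise. Typicality and $F_x$ are unchanged under $x\mapsto-x$.

Finally, let $d_0=\sqrt n\,\lambda^{-0.4}$. Let $\mathcal B_x$ be the event that there are $\zeta,\zeta'$ of norm at most $\lambda^{2.1}\sqrt n$ with $|\zeta-\zeta'|\geq d_0$ and
\begin{equation}\label{two}
\min(\sigma_\zeta(y),\sigma_{\zeta'}(y))-\tau X_y\geq-7t\quad\text{for all } y\in T_x^+.
\end{equation}

\begin{prop}\label{second}
For random $L$ and uniform $x$, the point $x$ is typical with high probability. If $L$ is equidistributed and $x$ is typical, then:
\begin{enumerate}
\item[(i)] $\pi_x\geq b(\rho)e^{\gamma n/2}$.
\item[(ii)] $\frac12e^{-n^{0.9}}\pi_x\leq\ex F_x\leq2e^{n^{0.9}}\pi_x$.
\item[(iii)] If $F_x(A')>0$ and $|A-A'|\leq n^{0.49}$, then $x+z(\zeta)$ is a $(-6t)$-hole for $A$, for some $|\zeta|\leq\rho+d_0$.
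\item[(iv)] $\pr(\mathcal B_x)\leq\exp(-V-cn\lambda^{0.2})$.
\end{enumerate}
\end{prop}

We also note that if $T$ is $T_x$ with few points deleted, then
\begin{equation}\label{delete}
\pr_0(H(T,G_x))\leq2\pi_x.
\end{equation}
Indeed, by (\ref{tails}) the deleted readings all equal $W$ with probability at least $\frac12$, independently of the others.

\begin{proof}[Proof of Proposition \ref{holes}(b)]
With high probability $L$ satisfies Proposition \ref{structure} and the set $\mathcal G$ of typical $x$ has measure at least $\frac12$. Fix such an $L$, and put
\[
Z=\int_{\mathcal G}F_x(A)\,dx,\qquad\Pi=\int_{\mathcal G}\pi_x\,dx\geq\tfrac12b(\rho)e^{\gamma n/2}.
\]
Both $b(\rho)$ and $\vol B(0,2\lambda^2)$ are $e^{-V+O(n\log\lambda)}$. We estimate $\ex Z^2$.

Consider first the nonexceptional pairs with $\dist(x\pm x',L)>2\lambda^2$ for both signs. Proposition \ref{structure}(ii), Lemma \ref{compare} and (\ref{delete}) give $\ex F_xF_{x'}\leq5e^{n^{0.9}}\pi_x\pi_{x'}$. The exceptional pairs contribute at most $\epsilon_n\leq\Pi^2$.

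By symmetry it remains to treat $x'\in x+B(0,2\lambda^2)$. Suppose $F_x(A)>0$, and fix a hole $x+z(\zeta)$ given by (iii). If also $F_{x'}(A)>0$, there is a hole $x'+z(\zeta'')=x+z(\zeta')$ with $|\zeta''|\leq\rho+d_0$ and $|\zeta'|\lesssim\lambda^2\sqrt n$. By Lemma \ref{linear}, (\ref{two}) holds. Outside $\mathcal B_x$ we therefore have $|\zeta-\zeta'|<d_0$. This confines $x'$ to a set of volume $b(\rho+2d_0)e^{o(n)}=b(\rho)e^{o(n)}$. So these pairs contribute at most
\[
b(\rho)e^{o(n)}\,\ex Z+2\vol B(0,2\lambda^2)\sup_{x\in\mathcal G}\pr(\mathcal B_x)\leq\Pi^2,
\]
by (i), (ii) and (iv).

It follows that $\pr(Z>0)\geq(\ex Z)^2/\ex Z^2\geq e^{-4n^{0.9}}$. By Gaussian isoperimetry, with high probability $A$ is within $n^{0.49}$ of some $A'$ with $Z(A')>0$. Now apply (iii).
\end{proof}

For (T4) we need a lower bound on the number of simplices containing a deep point. Such bounds are due to Wagner \cite{wa}. We include a proof, by a double count in the manner of Clarkson \cite{cl}, because our points are not in general position.

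\begin{lem}\label{depth}
Let $P$ be a finite multiset in $\rea^d$ with more than $m$ points in every open half-space bounded by a hyperplane through $0$. Suppose $0$ is not in the convex hull of any $d$ of its points. Then at least $m^{d+1}/(d+1)!$ simplices with vertices in $P$ contain $0$ in their interior.
\end{lem}

\begin{proof}
Let $N=\#P$, and lift the points to generic heights in $\rea^{d+1}$. Let $n_i$ count the simplices containing $0$ whose lifted hyperplane has exactly $i$ lifted points below it. After removing any $j\leq m$ points, $0$ is still in the convex hull, and exactly one facet of the lower hull lies over it. Thus
\[
\binom Nj=\sum_{i\leq j}n_i\binom{N-d-1-i}{j-i},\qquad0\leq j\leq m.
\]
By Vandermonde's identity, this triangular system has the solution $n_i=\binom{i+d}{d}$. So $\sum_{i\leq m}n_i=\binom{m+d+1}{d+1}$.
\end{proof}

\begin{proof}[Proof that $x$ is typical with high probability]
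By (\ref{volume}), $\vol\{s\leq\tau^2/3\}=o(1)$ and $\int e^{-2S\omega}\leq2e^{-S}$. Together with $\vol B(0,2\lambda^2)=o(1)$, this gives (T1). By (\ref{mean}) and the cap bound, with high probability $T_x^+$ has at most $e^{\lambda^6}$ points and no correlated pair. Lemma \ref{cancel} gives (T2).

For at most $\ell_1$ independent uniform directions, the spectral bound in (T3) fails with probability at most $e^{-cn}$ (see \cite[Theorem 4.6.1]{ve}). If $\omega(I)\leq\ell_1$ then $1\leq e^{2S\ell_1}\prod_{y\in I}e^{-2S\omega(y)}$, and $S\ell_1=o(n)$. So (\ref{mean}) gives (T3) for all linearly independent $I$.

Suppose $\sum a_y\theta_y=0$, with $\|a\|_2=1$, were a minimal dependence of weight at most $\ell_1$. Almost surely it has at least three terms, so its smallest coefficient has $a_y^2\leq\frac13$. Applying (T3) to the other terms gives $a_y^2\geq0.9(1-a_y^2)$, a contradiction. This proves (T3).

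We turn to (T4). By (\ref{tails}), $\nu_y\leq e^{-c\tau^2}$ on $T_x$. So for each monomial $\phi$, the sum $\sum_{T_x}\nu_y\phi(\theta_y)$ has variance at most $e^{-c\tau^2}$. There are $e^{O(\lambda^2)}$ monomials of degree at most $\lambda$, and with high probability all their sums are within $e^{-c'\tau^2}$ of their means. Then $\sum_{T_x}\nu_y=(1+o(1))V$. Moreover, under the normalized weights, each moment of $\sqrt n\ip{\theta_y}{v}$ tends to the Gaussian moment, uniformly over unit vectors $v$. By the method of moments, every open half-space through $0$ has weight $(\frac12+o(1))V$.

For almost every $x$, no affine hull of $n-1$ points of $\Lambda$ meets $\rea e_1$, and no affine hull of $n$ points contains $0$. Project $T_x$ to $e_1^\perp$ and take $\lfloor M\nu_y\rfloor$ copies of each point. Lemma \ref{depth} applies with $d=n-1$, and its simplices come from members of $\mathcal I$. Letting $M\to\infty$,
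\begin{equation}\label{wendel}
\sum_{I\in\mathcal I}\prod_{y\in I}\nu_y\geq e^{-o(n)}(V/2)^n/n!.
\end{equation}

For $n$ uniform directions, sign symmetry shows that the cone condition has probability $2^{1-n}$ and is independent of $\Delta$. Also $\Delta^2$ is a product of independent beta variables with parameters $(\frac i2,\frac{n-i}2)$, $1\leq i<n$. Their moments of order $-\frac14$ are $(n/i)^{1/4}(1+O(1/i))$, so $\ex\Delta^{-1/2}\leq e^{n/4+o(n)}$. By (\ref{mean}), the terms of (\ref{wendel}) with $\Delta(I)<e^{-n/2-\gamma n/4}$ have expected sum at most $e^{-\gamma n/8+o(n)}(V/2)^n/n!$. With high probability they make up less than half of (\ref{wendel}), which proves (T4).
\end{proof}

\begin{proof}[Proof of Proposition \ref{second}(i)]
Since $nW^2/(\rho^2S)\to\infty$, the cap bound and (T1) give $\vol G_x\geq\kappa_n\rho^n/2$. Consider the polyhedron
\[
\{\zeta:s(y)-\tau X_y+Y_y+\beta+\ip{\theta_y}{\zeta}\geq0\text{ for all }y\in T_x\}.
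\]
For $I\in\mathcal I$, let $E_I$ be the event that it has a vertex in $G_x$ with active set exactly $I$. This event implies (\ref{event}). Such a vertex is the unique minimizer or the unique maximizer of the first coordinate, so at most two of the $E_I$ occur.

For $\zeta\in G_x$ we have $\sigma_\zeta\geq\tau^2/4$ on $T_x$, and $|\zeta|^2/(2n)=\beta+O(1/n)$. By Lemma \ref{mass}, the constraints outside $I$ hold strictly at $\zeta$ with $\pr_0$-probability at least $e^{-V-o(n)}$. Therefore
\[
\pr_0(E_I)\geq e^{-V-o(n)}\Delta(I)\int_{G_x}\prod_{y\in I}f(s(y)+\beta+\ip{\theta_y}{\zeta})\,d\zeta.
\]
The set $G_x$ is symmetric, and $\ip{\theta_y}{\zeta}^2$ has average at most $2\rho^2/n$ on it. By Jensen's inequality and $(\log f)''\geq-\tau^{-2}$, the integral is at least $e^{-\rho^2/\tau^2}\vol(G_x)\prod_{y\in I}\nu_y$. Sum over $I$, and use (T4), (\ref{stirling}) and (\ref{psi}).
\end{proof}

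\begin{proof}[Proof of Proposition \ref{second}(ii)]
By (i), $\pi_x\geq e^{-n\lambda}$. Lemma \ref{compare} gives the upper bound, and also $\ex\Phi_x\geq e^{-n^{0.9}}\pi_x-\epsilon_n$. The first and third conditions defining $F_x$ remove at most $e^{-cn\lambda^2}$ from this expectation. To handle the second, we claim that
\begin{equation}\label{shift}
\ex\Phi_x(A+B)\leq e^{n^{0.99}}\pi_x\quad\text{whenever }|B|\leq D.
\end{equation}

Let $u=n^{-0.04}$. By (\ref{moved}), adding $B$ raises $-\tau X_y$ by more than $u$ for fewer than $n^{1.1}$ points of $T_x$. Delete them to obtain $T$. By (\ref{event}), the left side of (\ref{shift}) is at most $\pr_1(H(T,G_x))$, computed with $m_y=s(y)+u$. Use Lemma \ref{compare} to pass to $\pr_0$.

Under $\pr_0$, at most $n^{1.01}$ readings are below $W$, except with probability $\epsilon_n$. Compare the density of the readings with that for $m_y=s(y)$. Each reading below $W$ contributes a ratio of at most $e^{Ku}$. The others together contribute at most $\exp(2Ku\sum_Tq(s(y)-W))$. The total ratio is at most $\exp(2n^{0.98})$, and (\ref{shift}) follows from (\ref{delete}).

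For a unit vector $U$, Gaussian translation now gives
\[
\ex[\Phi_x(A);\ip{A}{U}\geq D]\leq e^{-D^2/2}\,\ex\Phi_x(A+DU)\leq e^{-D^2/3}\pi_x.
\]
If $\omega(I)\leq\ell_0$, the Gram matrix of $(w_y)_{y\in I}$ has norm at most $2$, by (T3) and Schur's product theorem. So $\|A\|_x>3D$ implies $\ip{A}{U}\geq D$ for some $U$ in a $\frac12$-net of the unit sphere of $\operatorname{span}(w_y)_{y\in I}$, for one such $I$. Each net can be taken with at most $5^{\ell_0}$ elements. By (T1), the number of sets $I$ is at most
\[
e^{2S\ell_0}\prod_{y\in\Lambda}(1+e^{-2S\omega(y)})\leq e^{2S\ell_0+1}.
\]
Since $S\ell_0=o(D^2)$, the second condition removes at most $e^{-D^2/4}\pi_x$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{second}(iii)]
The probability that $|Y_y|>t$ for at least $\ell_0/8$ points of $T_x$ is at most $(\#T_x\,e^{-Kt})^{\ell_0/8}$, which is less than $\Phi_x(A')$. So (\ref{event}) holds for $A'$, for some $\zeta_0\in G_x$ and some noise with fewer such points. Let $X_y$ now refer to $A$. By (\ref{moved}),
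\[
\sigma_{\zeta_0}(y)-\tau X_y\geq-2t
\]
on $T_x$ outside a set $J_1$ of at most $\ell_0/4$ points. Also $\|A\|_x\leq3D+2n^{0.49}\leq4D$.

Call $y\in\Lambda$ \emph{far} if $S<s(y)\leq n^{0.6}$, and let $J_2$ be the set of far points with $\tau X_y>s(y)/4$. Any $I\subset J_2$ with $\omega(I)\leq\ell_0$ satisfies $(S/4\tau)^2\omega(I)\leq16D^2$, and so $\omega(I)\leq\ell_0/4$. Single weights are less than $\ell_0/2$, so $\omega(J_2)\leq\ell_0/4$. Put $J=J_1\cup J_2$ and
\[
c_y=\begin{cases}\tau X_y-\sigma_{\zeta_0}(y)-3t,&y\in T_x,\\ \tau X_y-\sigma_{\zeta_0}(y)+s(y)/2,&y\text{ far}.\end{cases}
\]
Since $\sigma_{\zeta_0}\geq0.9s$ on $\Lambda$, we have $c_y\leq-t\omega(y)$ off $J$ and $c_y\leq\tau X_y$ on $J$.

We seek $\zeta_1$ with $|\zeta_1|\leq8\tau D$ and $\ip{\theta_y}{\zeta_1}\geq c_y$ for all these points. By the minimax theorem, it suffices to prove
\begin{equation}\label{dual}
\sum a_yc_y\leq8\tau D\,\Big|\sum a_y\theta_y\Big|\quad\text{whenever all }a_y\geq0.
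\end{equation}
We use the block argument of Cand\`es, Romberg and Tao \cite{crt}, with weights as in \cite{rw}. Order the points outside $J$ by decreasing $a_y$. Cut them into consecutive blocks $I_1,I_2,\dots$ of weight at most $\ell_1/2$, all but the last having weight at least $\ell_1/4$. Every coefficient in $I_{i+1}$ is at most $4\ell_1^{-1}\sum_{I_i}a_y\omega(y)$, so $\|a|_{I_{i+1}}\|_2\leq4\ell_1^{-1/2}\sum_{I_i}a_y\omega(y)$. By (T3),
\[
\|a|_J\|_2\leq2\Big|\sum_{J\cup I_1}a_y\theta_y\Big|\leq2\Big|\sum a_y\theta_y\Big|+\frac{16}{\sqrt{\ell_1}}\sum_{y\notin J}a_y\omega(y).
\]
The left side of (\ref{dual}) is at most $4\tau D\|a|_J\|_2-t\sum_{y\notin J}a_y\omega(y)$. As $64\tau D\leq t\sqrt{\ell_1}$, (\ref{dual}) follows.

Let $\zeta=\zeta_0+\zeta_1$. Then $|\zeta|\leq\rho+d_0$, and the quadratic term of $\sigma$ has changed by less than $t$. So $\sigma_\zeta(y)-\tau X_y$ is at least $-4t$ on $T_x$, and at least $s(y)/3$ at far points. By (T1) every other point of $\Lambda$ has $s>n^{0.6}$. Lemma \ref{linear} shows that $x+z(\zeta)$ is a $(-6t)$-hole.
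\end{proof}

\begin{proof}[Proof of Proposition \ref{second}(iv)]
Suppose (\ref{two}) holds. Move $\zeta$ and $\zeta'$ by independent uniform vectors of length at most $\lambda^{-6}\sqrt n$. By the cap bound, with probability at least $\frac12$, (\ref{two}) still holds with $-8t$ in place of $-7t$. By Fubini's theorem, $\pr(\mathcal B_x)$ is thus at most $e^{O(n\log\lambda)}$ times the largest probability of this weakened inequality for a fixed pair with $|\zeta|,|\zeta'|\leq2\lambda^{2.1}\sqrt n$ and $|\zeta-\zeta'|\geq d_0/2$.

Fix such a pair, with midpoint $\bar\zeta$. Delete from $T_x^+$ the few points where $\sigma_\zeta$, $\sigma_{\zeta'}$ or $\sigma_{\bar\zeta}$ is below $\tau^2/4$. Take $m_y=\min(\sigma_\zeta(y),\sigma_{\zeta'}(y))+9t$. Since
\[
\max(\sigma_\zeta,\sigma_{\zeta'})\geq\sigma_{\bar\zeta}+\frac{|\zeta-\zeta'|^2}{8n}\geq\sigma_{\bar\zeta}+\frac{\lambda^{-0.8}}{32},
\]
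we have
\[
q(m_y)\geq q(\sigma_\zeta(y)+9t)+q(\sigma_{\zeta'}(y)+9t)-q\left(\sigma_{\bar\zeta}(y)+\tfrac{1}{32}\lambda^{-0.8}\right).
\]
Lemma \ref{mass} with $S'=\lambda^5$ gives $\sum q(m_y)\geq V+cn\lambda^{0.2}$, and also $\sum q(m_y-W-2)\lesssim Ve^W$. If the weakened inequality holds, all readings are nonnegative with conditional probability at least $\frac12$. Under $\pr_0$ they are all nonnegative with probability at most $\exp(-\sum q(m_y))$. By (T2), Lemma \ref{compare} applies and gives (iv).
\end{proof}

\end{document}
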